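# The variance of modular symbols and of Euclid's algorithm, for every denominator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Mazur–Rubin conjecture on the variance of modular symbols, including the constant term, for every level and as the denominator tends to infinity through all integers. We also prove the corresponding two-term formula for the variance of the number of steps in Euclid's algorithm with a fixed denominator. The main tool is an elementary expansion estimate in $\mathrm{SL}_2(\mathbb Z/n)$, obtained by lifting one approximate eigenvector to many "old" ones.

## 1. Introduction

Let $a$ be uniformly distributed over the integers in $[1,q]$ coprime to $q$, and let $\bar a\in[1,q]$ be its inverse modulo $q$. Write $\mathbb E_q$ and $\mathrm{Var}_q$ for mean and variance, and put $e(x)=e^{2\pi ix}$. A quantity is *negligible* if it is $O(\exp(-(\log q)^\theta))$ for every fixed $\theta<1$.

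### Modular symbols

For $f\in S_2(\Gamma_0(N))$ put
$$\langle r\rangle=\operatorname{Re}\Big(2\pi i\int_{i\infty}^r f(z)\,dz\Big),\qquad C_f=\frac{16\pi^2}{\operatorname{vol}(\Gamma_0(N)\backslash\mathbb H)}\int_{\Gamma_0(N)\backslash\mathbb H}|f|^2\,dx\,dy .$$
When $f$ is the newform of an elliptic curve, the plus and minus modular symbols are constant multiples of the symbols attached to $f$ and $if$. Mazur and Rubin [MR, Conjecture 4.3(ii)] conjectured that $\mathrm{Var}_q\langle a/q\rangle-C_f\log q$ converges as $q\to\infty$ with $\gcd(q,N)$ fixed.

The conjecture was proved on average over $q$ by Petridis and Risager [PR] for squarefree $N$, and by Lee and Sun [LS] for all $N$. For prime $q$ it was proved by Blomer, Fouvry, Kowalski, Michel, Milićević and Sawin [B+, Theorem 9.2]. The closely related second moment of twisted $L$-functions has recently been evaluated for general moduli [MQW, Pa]; we do not use those results.

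**Theorem A.** *Let $N\ge1$ and $f\in S_2(\Gamma_0(N))$. There are constants $D_{f,d}$, for $d\mid N$, such that as $q\to\infty$ through all integers,*
$$\mathrm{Var}_q\langle a/q\rangle=C_f\log q+D_{f,\gcd(q,N)}+\text{negligible}.$$

The constants are given in (12).

### Euclid's algorithm

Let $\ell(a/q)$ be the length of the expansion $a/q=[0;a_1,\dots,a_\ell]$ with $a_\ell\ge2$. Porter [Po], refining work of Heilbronn, found $\mathbb E_q\ell$ with its constant term for every $q$.

The variance is well understood after averaging over denominators, through work of Hensley [He], Baladi and Vallée [BV, Theorem 3] and Ustinov [Us]. Over all reduced fractions in $(0,1)$ with denominator at most $T$, the mean and variance of $\ell$ are
$$c_0\log T+c_1+O(T^{-\gamma})\quad\text{and}\quad \sigma^2\log T+c_2+O(T^{-\gamma}). \tag{1}$$
Here $\gamma>0$, $c_0=12\log2/\pi^2$, and $\sigma^2=0.516\ldots$ is Hensley's constant. For a fixed denominator, Bykovskii [By] proved an upper bound of order $\log q$.

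**Theorem B.** *As $q\to\infty$ through all integers,*
$$\mathrm{Var}_q\,\ell(a/q)=\sigma^2\log q+c_2+\frac{\sigma^2}{2}-\frac{c_0^2}{4}+\text{negligible}.$$

### What is new

Limit laws for a fixed denominator, left open in [ABH], have very recently been obtained in [CLT] and [Ded]. Such laws live on a scale tending to infinity, so they do not determine the constant term of the variance. That term is sensitive to bounded contributions from the middle of the continued fraction.

To my knowledge, Theorem A was not known for general composite $q$, and Theorem B is new even for prime $q$. Our error terms fall short of a power saving. We prove nothing about the Mazur–Rubin conjecture on residues of modular symbols modulo a prime.

### Method

Fraczek, Mayer and Mühlenbruch [FMM] show that the matrices
$$B_r=\begin{pmatrix}r&0\\0&1\end{pmatrix}$$
lift an eigenfunction of the continued fraction transfer operator to nontrivial "old" eigenfunctions at higher level. They obtain the Hecke algebra from these lifts.

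We apply the same lifts to averages over long continued fraction steps, acting in a representation modulo $n$. One large singular value at level $1$ produces $2^{\omega(M)}$ large eigenvalues at level $M$. A trace bound forbids this. Playing multiplicity against a trace goes back to Kloosterman and to Sarnak and Xue [SX].

The outcome is a decorrelation between $a$ and $\bar a$ (Theorem 2). Estimates of this type, with a power saving, were obtained through the Bourgain–Gamburd method by Moshchevitin, Murphy and Shkredov [MMS], and for all moduli in a preprint of Zhang [Zh]. Our proof is independent of these and uses no product or sum-product theorem.

To reach the constant term we cut each statistic in two ways, slightly before and slightly after its midpoint. Identity (8) then expresses its square through three one-sided terms and one decorrelated term.

## 2. Expansion from old vectors

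Put
$$u(j)=\begin{pmatrix}1&j\\0&1\end{pmatrix},\qquad v(j)=\begin{pmatrix}1&0\\j&1\end{pmatrix},\qquad G_n=\mathrm{SL}_2(\mathbb Z/n).$$
Representations are unitary. The *level* of an irreducible representation of $G_n$ is the least $m\mid n$ such that it factors through $G_m$.

For positive integers $H,L$ define probability measures on $\mathrm{SL}_2(\mathbb Z)$ by
$$\mu_H=\sum_{|j|<H}\frac{H-|j|}{H^2}\,\delta_{u(j)},\qquad \mu'_{H,L}=\sum_{|j|<H}\frac{H-|j|}{H^2}\,\delta_{v(Lj)},\qquad \nu_{H,L}=\mu_H*\mu'_{H,L}.$$
Let $\Theta(n,H,L)$ be the maximum of $\|\rho(\nu_{H,L})\|$ over irreducible $\rho$ of level $n$.

**Proposition 1.** *Fix $\alpha,\varepsilon\in(0,1)$ and a function $L_0(q)=q^{o(1)}$. Then $\Theta(n,H,L)$ is negligible, uniformly for $q^\alpha\le n\le q$, $H\ge q^\varepsilon$ and $L\le L_0(q)$.*

### Preliminaries

If $t$ is negligible, then $t^{1/k}$ is negligible whenever $k\le(\log q)^{o(1)}$. Moreover, $t^k\le q^{-10}$ for some integer $k$ of that size.

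On an eigenvector of $\rho(u(1))$ with eigenvalue $e(\xi)$, $|\xi|\le\frac12$, the operator $A=\rho(\mu_H)$ acts by
$$\Big(\frac{\sin\pi H\xi}{H\sin\pi\xi}\Big)^2 .$$
This lies in $[0,1]$, is at most $(2H\xi)^{-2}$, and is at least $\frac12$ when $|\xi|\le1/(4H)$. The same holds for $A'=\rho(\mu'_{H,L})$ and $\rho(v(L))$. The eigenvalues of $AA'$ are those of $A^{1/2}A'A^{1/2}$, so they are nonnegative and
$$\|AA'\|^{2k}\le\|(AA')^k\|. \tag{2}$$

An irreducible $\rho$ of level $n$ has
$$\dim\rho\ge\varphi(n)2^{-\omega(n)-1}. \tag{3}$$
Indeed, $\rho(u(1))$ has an eigenvalue of order exactly $n$. For $n$ a power of $p$, this is because the conjugates of $u(n/p)$ generate the kernel of $G_n\to G_{n/p}$. The general case follows by taking tensor products. Conjugation by diagonal matrices then shows that the $r^2$-th power of this eigenvalue occurs for every unit $r$.

Let $\|\pi\|_n$ denote the $\ell^2$ norm of the reduction of a measure $\pi$ modulo $n$. By Plancherel, for irreducible $\rho$,
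$$\|\rho(\pi)\|_{HS}^2\le |G_n|\,\|\pi\|_n^2/\dim\rho . \tag{4}$$

### Step 1: the case $H\ge n$

The weights $(H-|j|)/H^2$ give each residue class modulo $n$ mass at most $2/n$. The matrix $u(x)v(Ly)u(z)$ modulo $n$ determines $Ly$ and $xLy$, and it determines $z$ once $x,y$ are known. So the fibre through $(x,y,z)$ has at most $L^2\gcd(y,n)$ points. Therefore
$$\|\mu_H*\mu'_{H,L}*\mu_H\|_n^2\le64L^2\tau(n)n^{-3}.$$
Since $\|AA'\|^2\le\|AA'A\|$, (3) and (4) give $\Theta(n,H,L)^4\le n^{-1}q^{o(1)}$.

### Step 2: at most three prime factors, all large

Suppose $n$ has at most three prime factors, counted with multiplicity, each at least $q^\alpha$. We induct on their number, for all $\alpha,\varepsilon,L_0$ simultaneously.

Every irreducible representation of level $n$ occurs in an irreducible representation $\rho$ of $\mathrm{GL}_2(\mathbb Z/n)$. The restriction of $\rho$ to $G_n$ has at most eight constituents, all of level $n$. It suffices to bound $\|\rho(\nu_{H,L})\|$.

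Fix an integer $k_0\ge2/\varepsilon$, and put
$$J=\lceil n^{1/(2k_0)}\rceil,\qquad \zeta=q^{-\varepsilon/2}.$$
Let $E(g,\zeta)$ be the span of the eigenvectors of $\rho(g)$ with eigenvalue $e(\xi)$, $|\xi|\le\zeta$.

**(a) Reduction to an angle.** Let $W$ be the orthogonal complement of the $u(1)$-fixed vectors in $E(u(1),\zeta)$, and let $W'=E(v(L),\zeta)$. Write $\Pi$ for orthogonal projections and put $t=\|\Pi_W\Pi_{W'}\|$. Then
$$\|\rho(\nu_{H,L})\|\le2t+\Theta(n,n,L)+O(q^{-\varepsilon}). \tag{5}$$

To see this, note that frequencies $|\xi|>\zeta$ contribute $O(q^{-\varepsilon})$. The pairing of $W$ with $W'$ contributes at most $t$. The invertible matrix $\left(\begin{smallmatrix}0&1\\L&0\end{smallmatrix}\right)$ interchanges $u(1)$ and $v(L)$ by conjugation, so the pairing with the roles reversed also contributes at most $t$. What remains is the pairing of the $u(1)$-fixed vectors with the $v(L)$-fixed vectors, which is at most $\Theta(n,n,L)$.

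By Step 1, it is enough to show that $t$ is negligible.

**(b) Old vectors.** Choose unit vectors $\phi\in W$ and $\psi\in W'$ with $\Pi_W\psi=t\phi$. Write $\phi=\sum\phi_m$, where $\phi_m$ has $u(1)$-eigenvalue $e(m/n)$ and $0<|m|\le\zeta n$.

Put $K=\lfloor\log q/(\log\log q)^2\rfloor$. Divide the first $K\lceil4\log q\rceil$ primes into groups of $K$. Each $m$ has at most $2\log q$ prime factors. Hence the product $M$ of some group has the property that
$$\phi'=\sum_{(m,M)=1}\phi_m\quad\text{satisfies}\quad\|\phi'\|^2\ge\tfrac12 .$$
These primes are at most $(\log q)^3$, so $M=q^{o(1)}$ and $(M,n)=1$. Also $\langle\phi',\psi\rangle=t\|\phi'\|^2$.

For $r\mid M$ define
$$\phi^{(r)}=\rho(B_r)^{-1}\phi'/\|\phi'\|,\qquad \psi^{(r)}=\rho(B_r)^{-1}\psi .$$
We have $u(1)B_r^{-1}=B_r^{-1}u(r)$ and $v(LM)B_r^{-1}=B_r^{-1}v(LM/r)$. Consequently
$$\phi^{(r)}\in E(u(1),M\zeta),\qquad \psi^{(r)}\in E(v(LM),M\zeta),\qquad \langle\phi^{(r)},\psi^{(r)}\rangle\ge t/\sqrt2 .$$
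The $2^K$ vectors $\phi^{(r)}$ are orthonormal. Indeed, the frequencies $rm$ of $\phi^{(r)}$ satisfy $|rm|<n/2$ and $\gcd(rm,M)=r$.

Let $P,P'$ be the projections onto $E(u(1),M\zeta)$ and $E(v(LM),M\zeta)$. By Ky Fan's principle, the largest $2^K$ eigenvalues of $PP'P$ have average at least $t^2/2$.

Since $M\zeta\le1/(4J)$, we have $\rho(\mu_J)\ge P/2$ and $\rho(\mu'_{J,LM})\ge P'/2$. Put $\nu=\nu_{J,LM}$, and let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $\rho(\nu)$. Two applications of the min–max principle give
$$2^{-K}\sum_{i\le2^K}\lambda_i\ge t^2/8. \tag{6}$$

**(c) A well-spread measure.** We claim that there are $k\le(\log q)^{o(1)}$, a constant $c>0$, and a measure $0\le\pi\le\nu^{*k}$ of mass $1-O(q^{-c})$ such that:

* every class modulo $n$ has mass at most $1/n$;
* every class modulo a proper divisor $d$ of $n$ has mass at most $2/|G_d|$.

The measure $\nu^{*k_0}$ is the law of
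$$g=u(j_1)v(LMj_2)\cdots u(j_{2k_0-1})v(LMj_{2k_0}).$$
The $j_i$ are independent, with atoms at most $1/J$, and the entries of $g$ are at most $(LMJ)^{2k_0}=nq^{o(1)}$.

Discard the tuples in which some $j_i$ is zero. Since $LM\ge4$, the matrices $u(1)$ and $v(LM)$ generate a free group. So the remaining tuples give distinct matrices, each of weight at most $J^{-2k_0}\le1/n$.

If two of these matrices are congruent modulo $n$, they have the form $g$ and $g+nY$, where $Y\ne0$ has entries $q^{o(1)}$. Comparing determinants gives
$$\operatorname{tr}(g^{-1}Y)=-n\det Y .$$
For fixed $Y$, the left side is a polynomial in the $j_i$ of degree at most $2k_0$. It is nonconstant, because the words with real parameters fill an open subset of $\mathrm{SL}_2(\mathbb R)$. By the Schwartz–Zippel lemma, the equation has probability at most $2k_0/J$.

Discard these tuples too, for all $q^{o(1)}$ choices of $Y$. We have lost mass at most $q^{o(1)}/J$, and the remaining measure $\pi_0$ has the first property.

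By induction, $\Theta(m,J,LM)$ is negligible for every proper divisor $m>1$ of $n$. Fourier inversion shows that $\nu^{*k_1}$ has the second property for some $k_1\le(\log q)^{o(1)}$. Take $\pi=\pi_0*\nu^{*k_1}$ and $k=k_0+k_1$.

**(d) The trace bound.** We show that $\|\rho(\pi)\|_{HS}\ll1$. Let $\chi$ be the character of $\rho$, and let $\pi'=\check\pi*\pi$, where $\check\pi(g)=\pi(g^{-1})$. Then $\|\rho(\pi)\|^2_{HS}=\int\chi\,d\pi'$, and $\pi'$ satisfies both bounds in (c).

*If $n$ is a prime or a product of two distinct primes,* the character table of $\mathrm{GL}_2(\mathbb F_p)$ gives, for $g\in G_n$,
$$|\chi(g)|\le\prod_{p\mid n}\big(2+p\,\mathbf 1_{g\equiv\pm I\ (p)}\big).$$
By (c), the integral of the right side is $O(1)$.

*If $n=p^2$,* restrict $\rho$ to the abelian group $I+pM_2(\mathbb F_p)$. Its weights form a conjugacy class $\mathcal O\subset M_2(\mathbb F_p)$, which is nonscalar because the level is $p^2$. The stabiliser of $Y\in\mathcal O$ is generated by this abelian group and by the abelian group $(\mathbb Z/p^2)[\tilde Y]^\times$, where $\tilde Y$ lifts $Y$. By Clifford theory, each weight space is irreducible under its stabiliser, and so is one-dimensional.

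Thus $|\chi(g)|$ is at most the number of fixed points of $g$ on $\mathcal O$. The group $G_p$ has at most two orbits on $\mathcal O$. Burnside's lemma and (c) give $\int|\chi|\,d\pi'\le4$.

*If $n$ has three prime factors,* let $p$ be the smallest and put $d=n/p$. Then $\|\pi\|_n^2\le\|\pi\|_d^2\le2/|G_d|$. Applying (3) and (4) to each constituent gives $\|\rho(\pi)\|_{HS}^2\ll p^3/n\le1$.

**(e) Conclusion of Step 2.** Write $s_i$ for singular values. By (6), Jensen's inequality and Weyl's inequality,
$$(t^2/8)^k\le2^{-K}\sum_{i\le2^K}s_i\big(\rho(\nu)^k\big)\le2^{-K/2}\|\rho(\pi)\|_{HS}+O(q^{-c}).$$
The right side is negligible and $k\le(\log q)^{o(1)}$. Hence $t$ is negligible.

### Step 3: general $n$

We may assume $\alpha\le\varepsilon/32$. Step 1 covers $q^\alpha\le n\le q^\varepsilon$. Suppose the proposition is known for $q^\alpha\le n\le q^b$, where $b\ge\varepsilon$, and let $q^b<n\le\min(q,q^{8b/7})$.

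There is a divisor $d$ of $n$ with $n/d\le n^{1/4}$ such that $\Theta(m,H,L)$ is negligible for all $m\mid d$ with $m\ge q^\alpha$:

* If $n$ has a divisor $n'\in[n^{1/8},n^{1/4}]$, take $d=n/n'\le q^b$.
* Otherwise, the prime factors of $n$ below $n^{1/8}$, with multiplicity, have product $n'<n^{1/8}$. Then $d=n/n'$ has at most three prime factors, each larger than $n^{1/4}$, and Step 2 applies.

The squared dimensions of the irreducible representations of level below $q^\alpha$ sum to at most $q^{4\alpha}$. So for a suitable $k\le(\log q)^{o(1)}$, Plancherel on $G_d$ gives
$$\|\nu_{H,L}^{*k}\|_n^2\le\|\nu_{H,L}^{*k}\|_d^2\le(q^{4\alpha}+1)/|G_d| .$$
By (2), (3) and (4),
$$\Theta(n,H,L)^{4k}\le(n/d)^3n^{-1}q^{4\alpha+o(1)}\le q^{-\varepsilon/8+o(1)} .$$
Thus $\Theta(n,H,L)$ is negligible. A bounded number of repetitions reaches $n\le q$, and Proposition 1 is proved. ∎

## 3. Decorrelation and sampling

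**Theorem 2.** *Fix $\varepsilon\in(0,1)$ and $N\ge1$. Let $F,G:[0,1]\to\mathbb R$ be bounded by $O(1)$ and have total variation $O(q^{1-\varepsilon})$. For every residue $s$ modulo $N$, the quantity*
$$\mathbb E_q\Big[\Big(F(a/q)-\int_0^1F\Big)\,G(\bar a/q)\,\mathbf 1_{\bar a\equiv s\ (N)}\Big]$$
*is negligible.*

*Proof.* Replace $\int F$ by $F_0=q^{-1}\sum_{x=1}^qF(x/q)$, at a cost of $O(q^{-\varepsilon})$. Define functions on $\mathbb P^1(\mathbb Z/q)$ by
$$\Phi(x:1)=F(x/q)-F_0,\qquad \Psi(1:x)=G(x/q)\mathbf 1_{x\equiv s\ (N)}\qquad(1\le x\le q),$$
each extended by zero. The quantity to be bounded is $\langle\Phi,\Psi\rangle/\varphi(q)$.

The matrices $u(j)$ and $v(j)$ act as translations on the two respective charts. Take $H=\lceil q^{\varepsilon/2}\rceil$, and let $A,A'$ be the operators of $\mu_H,\mu'_{H,N}$ on $\ell^2(\mathbb P^1(\mathbb Z/q))$. The bound on the variation gives
$$\|\Phi-A\Phi\|^2+\|\Psi-A'\Psi\|^2\ll Hq^{1-\varepsilon}.$$
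Hence $\langle\Phi,\Psi\rangle=\langle A'A\Phi,\Psi\rangle+O(q^{1-\varepsilon/4})$.

Decompose the space into irreducible representations of $G_q$. On those of level at least $q^{\varepsilon/4}$, the norm $\|A'A\|=\|AA'\|$ is negligible by Proposition 1.

On the others, each eigenvalue $e(\xi)$ of $u(1)$ has $\xi=0$ or $|\xi|\ge q^{-\varepsilon/4}$. Since $\Phi$ is orthogonal to the $u(1)$-fixed vectors, $A$ shrinks this part of $\Phi$ by a factor $O(q^{-\varepsilon/2})$. Finally, $\|\Phi\|\|\Psi\|\ll q\ll\varphi(q)\log\log q$. ∎

From now on put
$$\eta=10^{-3},\qquad y_1=\pi q^{-1-\eta},\qquad y_2=\pi^{-1}q^{-1+\eta}, \tag{7}$$
where $\pi=3.14\ldots$ serves only to make $y_1,y_2$ irrational. Note that $y_1y_2=q^{-2}$.

**Lemma 3.** *Let $F$ be continuous and $1$-periodic. Suppose that*

* *$|\hat F(h)|\le q^{o(1)}$ for all $h$;*
* *$|\hat F(h)|\le q^{-1/100+o(1)}$ for $q^{1-\eta}\le|h|\le q^{1+3\eta}$;*
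* *$\sum_{|h|>q^{1+3\eta}}|\hat F(h)|\ll1/q$.*

*Let $\gcd(s,N,q)=1$ and $S=\{t\bmod q:(s+Nt,q)=1\}$. Then the average of $F(t/q)$ over $S$ is $\hat F(0)+O(q^{-\eta/2})$.*

The case $N=1$, $s=0$ is the average $\mathbb E_qF(a/q)$.

*Proof.* Let $q'$ be the largest divisor of $q$ coprime to $N$. Then $S$ is a translate of $\{t:(t,q')=1\}$. The average of $e(ht/q)$ over $S$ vanishes unless $q/q'$ divides $h$. In that case it is a normalised Ramanujan sum modulo $q'$, times a phase. In all cases its modulus is at most $(h,q)/\varphi(q)$.

Since $\sum_{0<|h|\le T}(h,q)\le2T\tau(q)$, the three ranges of $h$ contribute $q^{-\eta+o(1)}$, $q^{3\eta-1/100+o(1)}$ and $O(1/q)$. ∎

We shall use the following identity. If $Z=X_1+Y_2=X_2+Y_1$, then
$$Z^2=X_1^2+Y_1^2-(X_1-X_2)^2+2X_2Y_2. \tag{8}$$
It follows by expanding $Z=X_2+(X_1-X_2)+Y_2$. In both applications, $X_j$ depends on $a$ and $Y_j$ on $\bar a$, at resolution $y_j$. Lemma 3 evaluates the first three terms of (8), and Theorem 2 evaluates the last.

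## 4. Proof of Theorem A

Let $g$ range over the finitely many forms $f|_2\gamma$ with $\gamma\in\mathrm{SL}_2(\mathbb Z)$. Each is a cusp form for $\Gamma(N)$. Write
$$U_g(z)=\operatorname{Re}\Big(2\pi i\int_{i\infty}^zg\Big)=\operatorname{Re}\sum_{n\ge1}\alpha_g(n)e(nz/N).$$
The function $y|g(x+iy)|$ is bounded. So for $y\le1$, the function $x\mapsto U_g(x+iy)$ is $O(\log(2/y))$ and has variation $O(1/y)$ on a unit interval.

### Two standard inputs

**Rankin–Selberg** [Ra]. For some $\delta\in(0,1)$,
$$\frac{16\pi^2}{N}\int_0^Ny^2|g(x+iy)|^2\,dx=C_f+O(y^\delta).$$
The left side equals $y^2I_g''(y)$, where $I_g(y)=\sum_n|\alpha_g(n)|^2e^{-4\pi ny/N}$. Integrating twice, we obtain constants $\beta_g$ with
$$I_g(y)=C_f\log(1/y)+\beta_g+O(y^\delta). \tag{9}$$

**Shifted convolutions** [Ha, Theorem 1]. Let $\lambda_1,\lambda_2$ be the normalised coefficients of two fixed holomorphic newforms, of any level and nebentypus. Fix positive integers $d_1,d_2$. Let $W$ be smooth and supported in $[\frac12,2]^2$, with each derivative $O(1)$. For $M_1\ge M_2\ge1$ and $h\ne0$,
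$$\sum_{d_1m\pm d_2n=h}\lambda_1(m)\lambda_2(n)W(m/M_1,n/M_2)\ll M_1^{9/10+o(1)}. \tag{10}$$
By Deligne's bound, the sum is also at most $M_2M_1^{o(1)}$.

**Lemma 4.** *For $y,y'\in\{y_1,y_2\}$, the function $x\mapsto U_g(Nx+iy)U_g(Nx+iy')$ satisfies the hypotheses of Lemma 3.*

*Proof.* The function is $O(\log^2q)$, and its coefficients decay exponentially once $|h|y_1$ is large. This gives the first and third hypotheses.

The form $g(Nz)$ lies in $S_2(\Gamma_1(N^2))$, so it is a linear combination of dilates of newforms. Hence $\sqrt n\,\alpha_g(n)$ is a fixed linear combination of sequences $\lambda(n/d)\mathbf 1_{d\mid n}$. The same holds for its complex conjugate.

The $h$-th Fourier coefficient is a sum over $\pm m\pm n=h$. Use a smooth dyadic partition, and call the two sizes $M_1\ge M_2$. Only $M_1\gg|h|$ contributes. The exponential factors can be absorbed into $W$. Each piece is at most
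$$(M_1M_2)^{-1/2}\min\big(M_1^{9/10},M_2\big)M_1^{o(1)}\le M_1^{-1/20+o(1)} .$$
So the coefficient is $O(|h|^{-1/21})$, which gives the second hypothesis. ∎

### The two decompositions

Take $\gamma=\left(\begin{smallmatrix}a&b\\q&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathbb Z)$, so that $d\equiv\bar a\pmod q$. The form $g_d=f|_2\gamma$ depends only on the point $(q:d)\in\mathbb P^1(\mathbb Z/N)$.

We have $\gamma\infty=a/q$, and $\gamma(-d/q+iy')=a/q+iy$ whenever $yy'=q^{-2}$. Therefore $\langle a/q\rangle=X_1+Y_2=X_2+Y_1$, where
$$X_j=U_f(a/q+iy_j),\qquad Y_j=-U_{g_d}(-d/q+iy_j).$$

The value $Y_j$ depends only on $d$ modulo $q$, so we may average over $d$ modulo $Nq$. Write $d=s+Nt$, where $s$ runs modulo $N$ subject to $\gcd(s,N,q)=1$, and $t$ lies in the set $S$ of Lemma 3. These sets all have the same size, and $g_d$ depends only on $s$.

Let $\beta^*$ be the average of $\beta_{g_d}$ over these classes $s$. Since $q$ is a unit multiple of $\gcd(q,N)$ modulo $N$, the number $\beta^*$ depends only on $f$ and $\gcd(q,N)$.

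### Evaluation

We have $\alpha_g(n)\ll n^{-1/2+o(1)}$, and $U_g$ has no constant term. So Lemma 3 gives $\mathbb E_q\langle a/q\rangle\ll q^{-\eta/2}$.

By Lemmas 3 and 4, Parseval's identity and (9), the following hold up to a power-saving error:
$$\begin{aligned}
2\,\mathbb E_qX_1^2&=C_f\log(1/y_1)+\beta_f,\\
2\,\mathbb E_qY_1^2&=C_f\log(1/y_1)+\beta^*,\\
2\,\mathbb E_q(X_1-X_2)^2&=I_f(y_1)+I_f(y_2)-2I_f\big(\tfrac{y_1+y_2}{2}\big)=C_f\big(\log(y_2/y_1)-2\log2\big).
\end{aligned}\tag{11}$$

For the last term of (8), take $d=\bar a$ and split according to $\bar a$ modulo $N$. The functions defining $X_2$ and $Y_2$ are $O(\log q)$ and have variation $O(q^{1-\eta})$. Also $\int_0^1U_f(x+iy_2)\,dx=0$. By Theorem 2, $\mathbb E_qX_2Y_2$ is negligible.

Insert (11) into (8) and use $y_1y_2=q^{-2}$. This proves Theorem A, with
$$D_{f,\gcd(q,N)}=C_f\log2+\tfrac12(\beta_f+\beta^*). \tag{12}$$
∎

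## 5. Proof of Theorem B

For $x\in(0,1)$ with convergents $p_i/q_i$, $i\ge0$, put
$$n_y(x)=\#\{i:|x-p_i/q_i|>y\},\qquad n_y^*=n_y-\mathbf 1_{(1/2,1)} .$$
For rational $x$ we use the expansion of odd length.

Only convergents with denominator below $y^{-1/2}$ are counted. The set of $x$ having a given $r/v$ as a convergent is an interval whose endpoints have denominators at most $2v$. Thus, for $y\le1$:

* $n_y\ll\log(2/y)$, and $n_y$ has total variation $O(1/y)$;
* the jumps of $n_y$ lie among the points $r/v$ and $r/v\pm y$ with $v\le2y^{-1/2}$;
* for $y\le y'$,
$$\int_0^1|n_y-n_{y'}|\ll(y'-y)/y . \tag{13}$$

### The two decompositions

Let $q\ge3$ and write $a/q=[0;a_1,\dots,a_m]$ with $m$ odd. Then $\bar a/q=[0;a_m,\dots,a_1]$. Moreover, $\ell=m-1$ if $a_m=1$, that is, if $\bar a/q>1/2$. Otherwise $\ell=m$.

For $0\le i<m$, the remainder $r_i=|aq_i-qp_i|$ is the continuant of $a_{i+2},\dots,a_m$. The $i$-th convergent of $a/q$ is at distance $r_i/(qq_i)$ from $a/q$. The $(m-1-i)$-th convergent of $\bar a/q$ is at distance $q_i/(qr_i)$ from $\bar a/q$. These two rational distances have product $q^{-2}$. By (7), it follows that
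$$\ell(a/q)=X_1+Y_2=X_2+Y_1,\qquad X_j=n_{y_j}(a/q),\quad Y_j=n^*_{y_j}(\bar a/q).$$

Let $F$ be any fixed polynomial of degree at most two in $n_{y_1}$, $n_{y_2}$ and $\mathbf 1_{(1/2,1)}$, extended periodically. Then $F\ll\log^2q$. The next lemma adapts Kaufman's argument for Fourier decay [Ka].

**Lemma 5.** *For $|h|\ge q^{1-\eta}$ we have $\hat F(h)\ll q^{-1/100}\log^2q$.*

*Proof.* Put $Q=q^{2/5}$ and $B=q^{1/100}$. Stop the expansion of an irrational $x$ at the first index $i$ with $q_i>Q$. The resulting words $w=(a_1,\dots,a_i)$ partition $(0,1)$, up to a null set, into cylinders
$$x=g_w(\xi)=\frac{p_i+p_{i-1}\xi}{D_w(\xi)},\qquad D_w(\xi)=q_i+q_{i-1}\xi,\qquad 0<\xi<1 .$$
We have $|g_w'|=D_w^{-2}$.

If $q_i>BQ$, then $x$ lies within $1/(vBQ)$ of a fraction with denominator $v\le Q$. Such $x$ have measure $O(1/B)$, and we discard these words.

For the remaining words, all convergents of index below $i$ are at distance at least $1/(2BQ^2)>y_2$ from $x$. Writing $\xi_k$ for the convergents of $\xi$, we get for $y\in\{y_1,y_2\}$
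$$n_y(g_w\xi)=i+\#\{k\ge0:|\xi-\xi_k|>yD_w(\xi)D_w(\xi_k)\}. \tag{14}$$

Group the words according to $i$, the value of $\mathbf 1_{a_1=1}$, and the square of side $Q/B$ containing $(q_i,q_{i-1})$. There are $O(B^3\log q)$ classes. Choose a word $w_0$ in each.

Within a class, $D_w/D_{w_0}=1+O(1/B)$. So (14) can differ for $w$ and $w_0$ only if, for some $k$,
$$|g_{w_0}(\xi)-g_{w_0}(\xi_k)|=y\,(1+O(1/B)).$$
Put $Y=yq_i^2<1$. The displayed condition forces $\xi_k$ to have denominator $O(Y^{-1/2})$. There are $O(1/Y)$ such fractions, and each accounts for a set of $\xi$ of measure $O(Y/B)$.

Hence $F(g_w\xi)=F(g_{w_0}\xi)$ outside a set of measure $O(1/B)$. By Cauchy–Schwarz,
$$|\hat F(h)|\ll\log^2q\,\Big(B^{-1}+\sum_{\mathcal C}\|S_{\mathcal C}\|_{L^2[0,1]}\Big),\qquad S_{\mathcal C}(\xi)=\sum_{w\in\mathcal C}\frac{e(-hg_w(\xi))}{D_w(\xi)^2}, \tag{15}$$
where $\mathcal C$ runs over the classes.

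Within a class, $w$ is determined by $(q_i,q_{i-1})$, and all the maps $g_w$ have the same orientation. For distinct $w,w'$ write $D_{w'}-D_w=\Delta+\Delta'\xi$, and put $R=\max(|\Delta|,|\Delta'|)$, so that $1\le R\le Q$.

In the corresponding term of $\|S_{\mathcal C}\|^2$, the derivative of the phase has modulus
$$|h|\,|\Delta+\Delta'\xi|\,\frac{D_w+D_{w'}}{(D_wD_{w'})^2}.$$
For $0<\lambda<1$, this is $\gg|h|\lambda R(BQ)^{-3}$ outside an interval of length $O(\lambda)$. The derivative is a rational function of bounded degree, so it has $O(1)$ intervals of monotonicity. The amplitude is monotone and at most $Q^{-4}$.

The first derivative test, with the best choice of $\lambda$, bounds the term by
$$O\Big(Q^{-4}(BQ)^{3/2}(|h|R)^{-1/2}\Big).$$
There are $O(Q^2)$ words $w$ in a class, and $O(R)$ words $w'$ for each $w$ and $R$. Including the diagonal, we obtain
$$\|S_{\mathcal C}\|^2\ll Q^{-2}+B^{3/2}Q|h|^{-1/2}\ll q^{-0.084}.$$
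The sum over classes in (15) is therefore $O(q^{-0.012}\log q)$, and the lemma follows. ∎

**Lemma 6.** *We have $\mathbb E_qF(a/q)=\int_0^1F+O(q^{-\eta/2})$.*

*Proof.* Put $K=q^{1+2\eta}$. Let $F^\flat$ be the convolution of $F$ with a fixed smooth probability density, rescaled to have support in $[-1/K,1/K]$. By Lemma 5, $F^\flat$ satisfies the hypotheses of Lemma 3.

We have $F^\flat(a/q)=F(a/q)$ unless $a/q$ is within $1/K$ of a point $r/v+z$, where $v\le V=2y_1^{-1/2}$ and $z\in\{0,\pm y_1,\pm y_2\}$. For fixed $v$ and $z$, this confines $av$ modulo $q$ to an interval of length $2qv/K$. That happens for at most $2qv/K+(v,q)$ values of $a$.

The total number of exceptions is therefore $O(qV^2/K+V\tau(q))=O(q^{1-\eta})$. Their contribution is $q^{-\eta+o(1)}$. ∎

### Evaluation

For large real $T$, define $y_1,y_2$ by (7) with $T$ in place of $q$, and put
$$\Lambda_1(T)=\int n_{y_1}+\int n^*_{y_2},$$
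$$\Lambda_2(T)=\int n_{y_1}^2+\int(n^*_{y_1})^2-\int(n_{y_1}-n_{y_2})^2+2\int n_{y_2}\int n^*_{y_2}.$$
The map $a\mapsto\bar a$ is a bijection, so Lemma 6 applies to both $X_j$ and $Y_j$. Theorem 2 applies to $X_2Y_2$. Hence (8) gives
$$\mathbb E_q\ell^k=\Lambda_k(q)+\text{negligible}\qquad(k=1,2). \tag{16}$$
By (13), the functions $\Lambda_k$ vary slowly:
$$\Lambda_k(T')-\Lambda_k(T)\ll\frac{T'-T}{T}\log T\qquad(T\le T'\le2T). \tag{17}$$

It remains to identify $\Lambda_k$ from the averaged result (1). Put
$$R_1(x)=c_0x+c_1,\qquad R_2(x)=R_1(x)^2+\sigma^2x+c_2 .$$
By (1), for some $\gamma'\in(0,1)$,
$$\sum_{q\le T}\varphi(q)\,\mathbb E_q\ell^k=\frac3{\pi^2}T^2R_k(\log T)+O(T^{2-\gamma'}).$$
Subtract this formula at $T$ from the same formula at $T+T^{1-\gamma'/2}$, and divide by the sum of $\varphi(q)$ over that interval. By (16) and (17),
$$\Lambda_k(T)=R_k(\log T)+\tfrac12R_k'(\log T)+\text{negligible}.$$
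Finally,
$$R_2+\tfrac12R_2'-\big(R_1+\tfrac12R_1'\big)^2=\sigma^2x+c_2+\frac{\sigma^2}{2}-\frac{c_0^2}{4}.$$
Taking $x=\log q$ and using (16) proves Theorem B. ∎
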